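\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fac}{Fac}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\W}{\mathfrak{W}}
\newcommand{\C}{\mathcal{C}}
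\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Nul}{\mathcal{Z}}
\newcommand{\sE}{\mathsf{E}}

\title{Wall and Chamber Structure for Tame Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the complement of the chambers of a tame algebra is a countable union of rational polyhedral cones of positive codimension, governed by one piecewise quadratic function. This proves the measure zero conjecture of Br\"ustle, Smith and Treffinger. It also proves Demonet's conjecture and the second brick-Brauer--Thrall conjecture for tame algebras. For an arbitrary algebra we determine the closure of the union of the chambers in terms of $E$-invariants, and deduce that $E$-tame algebras have dense $g$-vector fans.
\end{abstract}

\section{Introduction}

The stability conditions of King \cite{Ki} divide the space $\R^n$ into walls and chambers, for every finite-dimensional algebra $A$ with $n$ simple modules. The walls carry the scattering diagram of Bridgeland \cite{Br}. Br\"ustle, Smith and Treffinger \cite{BST} connected this geometry with the $\tau$-tilting theory of Adachi, Iyama and Reiten \cite{AIR}. They proved that the $g$-vectors of a $\tau$-tilting pair span a chamber, and that all chambers arise in this way when $A$ is $\tau$-tilting finite. Related results are due to Yurikusa \cite{Yu}, and Asai \cite{As1} later removed the finiteness assumption.

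\medskip

These theorems do not say how much of $\R^n$ the chambers occupy. In \cite{BST} an algebra is called \emph{$\tau$-tilting tame} if the closure of the union of its walls has measure zero. It is conjectured there that tame algebras have this property \cite[Conjecture 3.22]{BST}, and the problem of characterizing it algebraically is raised. The conjecture follows from work of Hille \cite{Hi} for tame quivers. Asai \cite{As2} proved it for special biserial algebras, by showing that the complement of the chambers lies in countably many hyperplanes. For general tame algebras the best result we know of is the theorem of Plamondon and Yurikusa \cite{PY} that the chambers are dense. Algebras with dense chambers are called \emph{$g$-tame} \cite{AY}. Density does not imply full measure for an open set, and the conjecture is left open in \cite{PY}.

\medskip

A second group of questions concerns the rational points outside the $g$-vector fan. Demonet \cite[Question 3.49]{De} asked whether every $\tau$-tilting infinite algebra has such a point. The second brick-Brauer--Thrall conjecture \cite{Mo,STV} predicts that every $\tau$-tilting infinite algebra has infinitely many bricks of some fixed dimension; it is proved in \cite{STV} for special biserial algebras. Demonet's conjecture implies it, by Pfeifer \cite{Pf} for $E$-tame algebras and by Mousavand and Paquette \cite{MP2} in general. Here \emph{$E$-tame} means that the $E$-invariant of Derksen and Fei \cite{DF} vanishes on the diagonal. Tame algebras are $E$-tame \cite{GLFS,PY}, and Asai and Iyama compare $E$-tameness with $g$-tameness in \cite[Section 6]{AI}.

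The purpose of this paper is to settle the three conjectures above for all tame algebras, and to characterize $g$-tameness algebraically for all algebras.

\subsection{Content}

We work over an algebraically closed field. Write $\W\subseteq\R^n$ for the complement of the union of the chambers, $\C_U$ for the cone of $g$-vectors of a $\tau$-rigid pair $U$, and $\G$ for the union of these cones. In Section \ref{sec:tame} we attach to $A$ a continuous function $q\colon\R^n\to\R$. It is piecewise quadratic, and it is computed from the dimension vectors of the submodules of the indecomposable projective and injective modules. We also attach to each $U$ a rational polyhedral cone $\K_U$, consisting of the vectors compatible with $U$. Our main result is the following (see Theorem \ref{thm:main} and Corollary \ref{cor:measure}).

\begin{theorem}\label{intro:main}
Let $A$ be a tame algebra. Then $\Nul=q^{-1}(0)$ is a finite union of rational polyhedral cones, and
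\[
\R^n\setminus\G=\bigcup_{U}\{\rho+\zeta : \rho\in\C_U,\ 0\neq\zeta\in\Nul\cap\K_U\},
\]
where $U$ runs over the $\tau$-rigid pairs. Moreover, $\W$ is a countable union of rational polyhedral cones of dimension at most $n-1$. In particular $A$ is $\tau$-tilting tame, and every vector whose coordinates are linearly independent over $\Q$ lies in the chamber of a $\tau$-tilting pair.
\end{theorem}

The bound $n-1$ is optimal, since the wall of a simple module is a hyperplane. The rationality of $\Nul$ has the following consequence (see Corollary \ref{cor:demonet}).

\begin{cor}
Let $A$ be tame and $\tau$-tilting infinite. Then some vector in $\Z^n$ lies outside $\G$, and $A$ has infinitely many bricks of the same dimension.
\end{cor}

The shape of the decomposition in Theorem \ref{intro:main} follows the description of the non-rigid region by Asai and Iyama, which Asai \cite{As2} made explicit for special biserial algebras. The idea that $\tau$-rigid modules with endomorphism rings of subquadratic dimension produce a rational point outside $\G$ is due to Mousavand and Paquette \cite[Theorem 1.3]{MP1}; see also the discussion of $\tau$-convergence in \cite[Section 1]{MP2}. The new ingredient is a bound on morphism spaces over tame algebras (Proposition \ref{prop:five}), which forces this subquadratic growth.

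\bigskip

In Section \ref{sec:E} the algebra is arbitrary. We study the limit $e(\theta,\eta)$ of the normalized $E$-invariants $E(a\theta,a\eta)/a^2$ and prove the following (see Theorem \ref{thm:dense}).

\begin{theorem}\label{intro:dense}
For every algebra $A$, the closure of the union of the chambers equals the closure of the interior of $\{\theta\in\R^n : e(\theta,\theta)=0\}$. The algebra is $g$-tame if and only if for every $\theta\in\Z^n$ there is an integer $a\geq1$ with $E(a\theta,a\theta)=0$. In particular, every $E$-tame algebra is $g$-tame.
\end{theorem}

Plamondon and Yurikusa \cite{PY} conjecture that all $g$-tame algebras, including the wild ones, are $\tau$-tilting tame. We prove that for a $g$-tame algebra, $\W$ meets every rational plane through a strictly positive vector in only countably many rays. This gives their conjecture for $n=2$. We have not been able to decide it for wild algebras with $n\geq3$, nor to decide Demonet's conjecture for wild algebras.

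\section{Preliminaries}\label{sec:prelim}

Throughout, $k$ is an algebraically closed field and $A$ is a basic finite-dimensional $k$-algebra. Modules are finite-dimensional, and $\hom(M,N)=\dim\Hom_A(M,N)$. The simple modules are $S(1),\dots,S(n)$, with projective covers $P(l)$ and injective envelopes $I(l)$. We write $\tau$ for the Auslander--Reiten translation and $\nu$ for the Nakayama functor. See \cite{ASS} for the standard facts about them.

For $\theta\in\R^n$ we put $|\theta|=\max_l|\theta_l|$, and $\theta(N)$ denotes the inner product of $\theta$ with the dimension vector $[N]$. We write $\theta<\eta$ if $\theta_l<\eta_l$ for all $l$. In that case $\theta(N)<\eta(N)$ for every $N\neq0$. A subspace or polyhedral cone in $\R^n$ is \emph{rational} if it is generated by finitely many integer vectors.

A module $N$ is \emph{$\theta$-semistable} if $\theta(N)=0$ and $\theta(L)\leq0$ for all submodules $L$. A nonzero semistable module is \emph{$\theta$-stable} if the inequality is strict for $0\neq L\neq N$. Let $\D(N)$ be the set of $\theta$ for which $N$ is semistable; it is a \emph{wall} if it has codimension one. Put
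\[
\W=\overline{\bigcup_{N\neq0}\D(N)}.
\]
The \emph{chambers} are the connected components of $\R^n\setminus\W$.

\medskip

A \emph{$\tau$-rigid pair} $U=(M,P)$ consists of a basic module $M$ and a basic projective module $P$ with $\Hom(M,\tau M)=0=\Hom(P,M)$. We use the notation
\[
U^+=M,\qquad U^-=\tau M\oplus\nu P,\qquad \ell(U)=\dim U^++\dim U^-,
\]
so that $\Hom(U^+,U^-)=0$. Let $U_1,\dots,U_t$ be the indecomposable summands of $U$, each of the form $(M_i,0)$ or $(0,P_i)$. The pair is \emph{$\tau$-tilting} if $t=n$. We identify $\Z^n$ with the Grothendieck group of projective modules, with basis given by the $P(l)$. The $g$-vector $g_i$ of $(M_i,0)$ is the class of $P^0$ minus the class of $P^{-1}$, where $P^{-1}\to P^0$ is a minimal projective presentation of $M_i$. The $g$-vector of $(0,P_i)$ is minus the class of $P_i$. By \cite[Theorem 1.4]{AR}, every module $N$ satisfies
\begin{equation}\label{eq:AR}
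g_i(N)=\hom(U_i^+,N)-\hom(N,U_i^-).
\end{equation}
Let $\C_U=\sum_i\R_{\geq0}\,g_i$, and let $\G$ be the union of all the $\C_U$, including $\C_0=\{0\}$. For $\theta\in\C_U$, formula \eqref{eq:AR} gives
\begin{equation}\label{eq:signs}
\begin{aligned}
\theta(N)&\geq0\quad\text{if }\Hom(N,U^-)=0,\text{ in particular if }N\in\Fac U^+,\\
\theta(N)&\leq0\quad\text{if }\Hom(U^+,N)=0,\text{ in particular if }N\in\Sub U^-.
\end{aligned}
\end{equation}

\begin{theorem}[{\cite[Theorems 2.10, 5.1 and 5.5]{AIR}, \cite{AS}}]\label{thm:AIR}
Every $\tau$-rigid pair $U$ is a summand of a $\tau$-tilting pair, and the $g$-vectors of the indecomposable summands of a $\tau$-tilting pair form a basis of $\Z^n$. An indecomposable $\tau$-rigid pair is determined by its $g$-vector. Both $(\Fac U^+,(U^+)^\perp)$ and $({}^\perp U^-,\Sub U^-)$ are torsion pairs.
\end{theorem}

Taking $N$ simple in \eqref{eq:AR} shows that $|g_i|\leq\ell(U_i)$. Hence only finitely many indecomposable $\tau$-rigid pairs have a given value of $\ell$, and there are countably many $\tau$-rigid pairs. The algebra is \emph{$\tau$-tilting finite} if there are finitely many.

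\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{BST}, \cite[Theorem 3.17]{As1}}]\label{thm:BST}
If $U$ is a $\tau$-rigid pair with $t$ indecomposable summands and $\theta$ is in the relative interior of $\C_U$, then there are exactly $n-t$ isomorphism classes of $\theta$-stable modules. The chambers are precisely the interiors of the cones $\C_T$ with $T$ a $\tau$-tilting pair.
\end{theorem}

Thus $\G$ and the union of the chambers have the same closure, and
\begin{equation}\label{eq:W}
\W=(\R^n\setminus\G)\ \cup\bigcup_{U\text{ not $\tau$-tilting}}\C_U .
\end{equation}

Finally, $A$ is \emph{tame} if for each $d$ there are finitely many $k[x]$-$A$-bimodules $B$, free of finite rank over $k[x]$, such that all but finitely many indecomposable modules of dimension $d$ are isomorphic to some $k[x]/(x-c)\otimes_{k[x]}B$. Representation-finite algebras are included. If $A$ is tame, so is its opposite algebra.

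\begin{theorem}[{\cite[Theorem 1.1]{PY}}]\label{thm:PY}
If $A$ is tame, then $\G$ is dense in $\R^n$.
\end{theorem}

\section{The complement of the chambers of a tame algebra}\label{sec:tame}

We first construct the function $q$, which is positive on $\G\setminus\{0\}$ for any algebra. We then show that over a tame algebra it vanishes at the limits of $g$-vectors of large $\tau$-rigid modules.

\subsection{A piecewise quadratic function}

For a module $N$ put
\[
h_N(\theta)=\max_{L\subseteq N}\theta(L),\qquad
h^*_N(\theta)=\max_{L\subseteq N}\bigl(-\theta(N/L)\bigr)=h_N(\theta)-\theta(N),
\]
where $L$ runs over the submodules of $N$. These are the tropical $F$-polynomials of Fei \cite{Fei}. Each is a maximum of finitely many integral linear forms.

\begin{defi}
For $\theta\in\R^n$ let
\[
q(\theta)=\sum_{l=1}^n\theta_l\bigl(h_{I(l)}(\theta)-h^*_{P(l)}(\theta)\bigr),
\]
and let $\Nul=q^{-1}(0)$.
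\end{defi}

As the next lemma shows, on $\G$ the first half of this sum pairs a $g$-vector with the corresponding dimension vector. That pairing is studied in \cite{HY}.

\begin{lem}\label{lem:q}
Let $U$ be a $\tau$-rigid pair and $\theta=\sum_i\alpha_ig_i\in\C_U$. Then
\begin{gather}
\sum_i\alpha_i\,\ell(U_i)\leq2|\theta|\dim A,\label{eq:size}\\
q(\theta)=\sum_i\alpha_i\bigl(\theta(U_i^+)-\theta(U_i^-)\bigr)
=\sum_{i,j}\alpha_i\alpha_j\bigl(\hom(U_i^+,U_j^+)+\hom(U_i^-,U_j^-)\bigr).\label{eq:q}
\end{gather}
In particular, $q>0$ on $\G\setminus\{0\}$.
\end{lem}

\begin{proof}
For a submodule $L$ of a module $N$, formula \eqref{eq:AR} gives
\[
\theta(L)\leq\sum_i\alpha_i\hom(U_i^+,L)\leq\sum_i\alpha_i\hom(U_i^+,N).
\]
Both inequalities are equalities when $L$ is the sum of the images of all maps $U^+\to N$, because then $\Hom(L,U^-)=0$. Therefore $h_N(\theta)=\sum_i\alpha_i\hom(U_i^+,N)$, and by \eqref{eq:AR} again $h_N^*(\theta)=\sum_i\alpha_i\hom(N,U_i^-)$. In particular
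\[
h_{I(l)}(\theta)=\sum_i\alpha_i[U_i^+]_l,\qquad h^*_{P(l)}(\theta)=\sum_i\alpha_i[U_i^-]_l .
\]
Summing over $l$ gives \eqref{eq:size}, since $h_N(\theta)$ and $h_N^*(\theta)$ are at most $|\theta|\dim N$. The same identities give the first equality in \eqref{eq:q}. The second follows from \eqref{eq:AR} and $\Hom(U^+,U^-)=0$.
\end{proof}

\begin{lem}\label{lem:rational}
If $\G$ is dense in $\R^n$, then $\Nul$ is a finite union of rational polyhedral cones.
\end{lem}

\begin{proof}
Consider the hyperplanes $\theta(L)=\theta(L')$, where $L$ and $L'$ are submodules of the same $I(l)$ or $P(l)$ with $[L]\neq[L']$. They are finite in number, and they partition $\R^n$ into finitely many relatively open cones $\sigma$ with rational polyhedral closures. On $\overline\sigma$ the functions $h_{I(l)}$ and $h^*_{P(l)}$ are integral linear forms. Hence $q$ agrees on $\overline\sigma$ with a rational quadratic form $q_\sigma$ on the span of $\sigma$. Let $V_\sigma$ be the radical of $q_\sigma$, which is a rational subspace.

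By Lemma \ref{lem:q} and continuity, $q\geq0$ everywhere. A zero of $q$ in $\sigma$ is therefore a local minimum of $q_\sigma$, so it lies in $V_\sigma$. Conversely, $q$ vanishes on $\overline\sigma\cap V_\sigma$. Thus $\Nul=\bigcup_\sigma(\overline\sigma\cap V_\sigma)$.
\end{proof}

\begin{defi}
For a $\tau$-rigid pair $U$, let $\K_U$ be the set of $\theta\in\R^n$ that are nonnegative on all quotients of $U^+$ and nonpositive on all submodules of $U^-$.
\end{defi}

This is a rational polyhedral cone, a closed version of the neighbourhood of $U$ used in \cite{As1,As2}. Every module in $\Fac U^+$ is filtered by quotients of $U^+$, and dually. So a vector in $\K_U$ is nonnegative on $\Fac U^+$ and nonpositive on $\Sub U^-$. By \eqref{eq:signs}, if $U$ is a summand of a $\tau$-rigid pair $T$, then $\C_T\subseteq\K_U$.

\begin{lem}\label{lem:cancel}
Let $\rho\in\C_U$ and $\zeta\in\K_U$. If $\rho+\zeta\in\G$, then $\zeta\in\G$.
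\end{lem}

\begin{proof}
Choose a $\tau$-tilting pair $T$ with $\rho+\zeta\in\C_T$. We first show that $\zeta$ is nonnegative on $\Fac T^+$ and nonpositive on $(T^+)^\perp$.

Let $N\in\Fac T^+$, and take $L\subseteq N$ with $L\in\Fac U^+$ and $N/L\in(U^+)^\perp$. Then $\zeta(L)\geq0$. By \eqref{eq:signs} we have $\rho(N/L)\leq0\leq(\rho+\zeta)(N/L)$, so $\zeta(N/L)\geq0$. Hence $\zeta(N)\geq0$.

Let $N\in(T^+)^\perp$, and take $L\subseteq N$ with $L\in{}^\perp U^-$ and $N/L\in\Sub U^-$. Then $\zeta(N/L)\leq0$. By \eqref{eq:signs} we have $(\rho+\zeta)(L)\leq0\leq\rho(L)$, so $\zeta(L)\leq0$. Hence $\zeta(N)\leq0$.

Now fix $\eta$ in the interior of $\C_T$, and suppose that $N$ is $(\eta+s\zeta)$-semistable for some $s\geq0$. A nonzero submodule $L\in\Fac T^+$ of $N$ would have $\eta(L)>0$ by \eqref{eq:AR}, and $\zeta(L)\geq0$, which is impossible. So $N\in(T^+)^\perp$. Then $\zeta(N)\leq0$, and $\eta$ is nonpositive on all submodules of $N$. It follows that $N$ is $\eta$-semistable, so $N=0$.

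By Theorem \ref{thm:BST}, every boundary point of $\C_T$ has a nonzero semistable module. The half-line $\eta+\R_{\geq0}\zeta$ therefore stays in $\C_T$, and $\zeta\in\C_T$.
\end{proof}

\subsection{Morphisms to indecomposable modules}

The next proposition is the point at which we use the definition of tameness. Its proof transports the classical two-parameter family of five lines in a plane into the module category.

\begin{prop}\label{prop:five}
Let $A$ be tame, let $Y$ be an indecomposable module, and let $N$ be any module.
\begin{enumerate}
\item If $\Hom(N,\tau Y)=0$, then $\hom(N,Y)\leq4(\dim N)^2$.
\item If $\Hom(\tau^{-1}Y,N)=0$, then $\hom(Y,N)\leq4(\dim N)^2$.
\end{enumerate}
\end{prop}

\begin{proof}
The second statement is the first one for the opposite algebra, so we prove the first. The hypothesis and the Auslander--Reiten formula give
\begin{equation}\label{eq:ext}
\Ext^1(Y,L)=0\quad\text{for all }L\in\Fac N.
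\end{equation}
The algebra $R=\End(Y)$ is local with residue field $k$. So there is a complete flag of $R$-stable subspaces $0=Y_0\subset Y_1\subset\dots\subset Y_r=Y$, and each $\psi\in R$ acts on all the lines $Y_i/Y_{i-1}$ by its residue $\overline\psi\in k$. For a subspace $L\subseteq Y$, put
\[
\lambda(L)=\{i : L\cap Y_i\not\subseteq Y_{i-1}\}.
\]
This set has $\dim L$ elements, and it increases with $L$. For $0\neq\varphi\in\Hom(N,Y)$ let $t(\varphi)=\max\lambda(\im\varphi)$, and let $J$ be the set of all values $t(\varphi)$.

Filter $\Hom(N,Y)$ by the subspaces $\{\varphi:\im\varphi\subseteq Y_i\}$. The $i$-th factor embeds in $\Hom_k(N,Y_i/Y_{i-1})$, and it vanishes unless $i\in J$. Hence $\hom(N,Y)\leq|J|\dim N$. We assume that $|J|>4\dim N$ and derive a contradiction.

Choose maps $\varphi_1,\dots,\varphi_5$, with images $N_1,\dots,N_5$, recursively so that $t_j=t(\varphi_j)$ is the largest element of $J\setminus\lambda(N_1+\dots+N_{j-1})$. This is possible because the set removed has at most $4\dim N$ elements. As $t_j\in\lambda(N_j)$, we have $t_1>t_2>\dots>t_5$. For a tuple $V=(V_1,\dots,V_5)$ of lines in $k^2$, define
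\[
L_V=\sum_{j=1}^5V_j\otimes N_j\subseteq k^2\otimes Y,\qquad M_V=(k^2\otimes Y)/L_V .
\]
We claim that
\begin{equation}\label{eq:graded}
\text{the image of }L_V\cap(k^2\otimes Y_{t_j})\text{ in }k^2\otimes(Y_{t_j}/Y_{t_j-1})\cong k^2\text{ is }V_j.
\end{equation}
The image contains $V_j$, because $N_j$ lies in $Y_{t_j}$ but not in $Y_{t_j-1}$. Conversely, let $u=\sum_iu_i$ lie in $k^2\otimes Y_{t_j}$, with $u_i\in V_i\otimes N_i$. For $i>j$ we have $u_i\in k^2\otimes Y_{t_j-1}$, and $u_j\in k^2\otimes Y_{t_j}$. Therefore
\[
\sum_{i<j}u_i\in k^2\otimes\bigl((N_1+\dots+N_{j-1})\cap Y_{t_j}\bigr)\subseteq k^2\otimes Y_{t_j-1},
\]
where the inclusion holds by the choice of $t_j$. So $u$ and $u_j$ have the same image, which proves \eqref{eq:graded}. In particular $M_V\neq0$.

By \eqref{eq:ext}, every morphism $M_V\to M_{V'}$ lifts to an endomorphism $\psi$ of $k^2\otimes Y$ with $\psi(L_V)\subseteq L_{V'}$. View $\psi$ as a $2\times2$ matrix over $R$, with residue matrix $\overline\psi$ over $k$. It preserves each $k^2\otimes Y_i$ and acts on the successive quotients by $\overline\psi$. So \eqref{eq:graded} yields $\overline\psi(V_j)\subseteq V'_j$ for all $j$.

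For $(a,b)\in k^2$, let $M_{a,b}=M_V$, where the lines of $V$ are spanned by
\[
(1,0),\quad(0,1),\quad(1,1),\quad(1,a),\quad(1,b).
\]
For a morphism $M_{a,b}\to M_{a',b'}$, the first three lines force $\overline\psi$ to be scalar. The last two force it to vanish unless $(a,b)=(a',b')$. Matrices with zero residue form a nilpotent ideal. Consequently every endomorphism of $M_{a,b}$ is a scalar plus a nilpotent, and for $(a,b)\neq(a',b')$ every composite $M_{a,b}\to M_{a',b'}\to M_{a,b}$ is nilpotent. The modules $M_{a,b}$ are thus indecomposable and pairwise non-isomorphic.

The module $M_{a,b}$ is the cokernel of a map $N^5\to Y^2$ depending polynomially on $(a,b)$. On a dense open set $O\subseteq k^2$ this map has constant rank and its image has a fixed vector space complement. We obtain a morphism from $O$ to a variety of $d$-dimensional modules. For each bimodule $B$ in the definition of tameness, the set
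\[
\{((a,b),c)\in O\times k : M_{a,b}\cong k[x]/(x-c)\otimes_{k[x]}B\}
\]
is constructible and projects injectively to $k$. So it has dimension at most one. The projections of finitely many such sets cannot cover all but finitely many points of the surface $O$. This contradicts tameness.
\end{proof}

\begin{prop}\label{prop:limit}
Let $A$ be tame. Let $U^{(m)}$ be nonzero $\tau$-rigid pairs, and let $\ell_m$ be the least value of $\ell$ on the indecomposable summands of $U^{(m)}$. Suppose that $\ell_m\to\infty$ and that vectors $\zeta_m\in\C_{U^{(m)}}$ converge to $\zeta$. Then $q(\zeta)=0$.
\end{prop}

\begin{proof}
Fix $\varepsilon>0$. By Theorem \ref{thm:PY} there are $\tau$-rigid pairs $T,T'$ and vectors $\eta\in\C_T$, $\eta'\in\C_{T'}$, at distance less than $\varepsilon$ from $\zeta$, with $\eta<\zeta<\eta'$. For large $m$ the same conditions hold with $\zeta_m$ in place of $\zeta$, and $\ell_m>\dim A$. Every indecomposable summand of $U^{(m)}$ then has the form $(Y,0)$ with $Y$ not projective. Fix such a $Y$.

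The image $L$ of a morphism $T^+\to\tau Y$ satisfies $\zeta_m(L)\leq0\leq\eta(L)$ by \eqref{eq:signs}. Since $\eta<\zeta_m$, we get $L=0$. Thus $\Hom(T^+,\tau Y)=0$. Let $\beta_s$ be the coefficients of $\eta$ in the $g$-vectors of the summands $T_s$. By \eqref{eq:AR} and Proposition \ref{prop:five}(1),
\[
\eta(Y)\leq\sum_s\beta_s\hom(T_s^+,Y)\leq4\sum_s\beta_s(\dim T_s^+)^2=:K.
\]
In the same way, the image $L$ of a morphism $Y\to(T')^-$ satisfies $\eta'(L)\leq0\leq\zeta_m(L)$, so it is zero. Proposition \ref{prop:five}(2), applied to the indecomposable module $\tau Y$, now gives $-\eta'(\tau Y)\leq K'$. The constants $K$ and $K'$ do not depend on $m$ or $Y$. Hence
\[
\zeta_m(Y)-\zeta_m(\tau Y)\leq K+K'+\varepsilon(\dim Y+\dim\tau Y)
\leq\Bigl(\frac{K+K'}{\ell_m}+\varepsilon\Bigr)\ell(Y,0).
\]
Inserting this in \eqref{eq:q} and using \eqref{eq:size}, we find
\[
0\leq q(\zeta_m)\leq2|\zeta_m|\dim A\,\Bigl(\frac{K+K'}{\ell_m}+\varepsilon\Bigr).
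\]
Let $m\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{From $\tau$-rigid pairs to the complement of the chambers}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $A$ be tame.
\begin{enumerate}
\item The set $\Nul$ is a finite union of rational polyhedral cones.
\item A vector $\theta$ lies outside $\G$ if and only if $\theta=\rho+\zeta$ with $\rho\in\C_U$ and $0\neq\zeta\in\Nul\cap\K_U$, for some $\tau$-rigid pair $U$.
\item The set $\W$ is a countable union of rational polyhedral cones of dimension at most $n-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) This follows from Theorem \ref{thm:PY} and Lemma \ref{lem:rational}.

(2) Suppose that $\theta=\rho+\zeta$ as in the statement. Then $\zeta\notin\G$ by Lemma \ref{lem:q}, so $\theta\notin\G$ by Lemma \ref{lem:cancel}.

Conversely, let $\theta\notin\G$. By Theorem \ref{thm:PY}, it is a limit of vectors
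\[
\theta_m=\sum_{i=1}^n\alpha_{m,i}\,g_{m,i}\in\C_{T^{(m)}},
\]
where $T^{(m)}$ is $\tau$-tilting with indecomposable summands $T^{(m)}_i$. The coefficients are bounded, by \eqref{eq:size}. Pass to a subsequence and renumber the summands. We may then assume that, for some $t$, the pair $T_i^{(m)}$ is independent of $m$ and $\alpha_{m,i}$ converges for $i\leq t$, while $\ell(T_i^{(m)})\to\infty$ for $i>t$.

Let $U$ be the direct sum of the first $t$ summands. The vectors $\sum_{i\leq t}\alpha_{m,i}g_{m,i}$ converge to some $\rho\in\C_U$. The vectors $\zeta_m=\sum_{i>t}\alpha_{m,i}g_{m,i}$ lie in the closed cone $\K_U$ and converge to $\zeta=\theta-\rho$, so $\zeta\in\K_U$. As $\theta\notin\G$, we have $\zeta\neq0$ and $t<n$. Proposition \ref{prop:limit} gives $\zeta\in\Nul$.

(3) Write $\Nul=\Nul_1\cup\dots\cup\Nul_r$ as in (1). Consider the rational polyhedral cones
\[
\C_U+(\Nul_s\cap\K_U)\qquad\text{with }\Nul_s\cap\K_U\neq\{0\}.
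\]
There are countably many of them. By (2) they cover $\R^n\setminus\G$, and each has a dense subset contained in $\R^n\setminus\G$. So they lie in the closed set $\W$. By \eqref{eq:W}, these cones and the cones $\C_U$ with $U$ not $\tau$-tilting have union $\W$. The chambers are dense, so each of these cones has empty interior, and hence dimension at most $n-1$.
\end{proof}

A rational cone of dimension at most $n-1$ lies in a rational hyperplane. We obtain the conjecture of \cite{BST} in the following strong form.

\begin{cor}\label{cor:measure}
Let $A$ be tame. Then $\W$ has Lebesgue measure zero and Hausdorff dimension $n-1$. Every vector whose coordinates are linearly independent over $\Q$ lies in the chamber of a $\tau$-tilting pair.
\end{cor}

For the next corollary we need two known results. An algebra is $\tau$-tilting finite if and only if it has finitely many bricks \cite[Theorem 4.2]{DIJ}. If $\Z^n\not\subseteq\G$, then for some $\theta\in\Z^n$ there are infinitely many $\theta$-stable bricks with the same dimension vector \cite[Theorem A]{MP2}; for tame algebras this is already in \cite{Pf}.

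\begin{cor}\label{cor:demonet}
For a tame algebra $A$ the following are equivalent:
\begin{enumerate}
\item $A$ is $\tau$-tilting finite;
\item $A$ has only finitely many bricks of each dimension;
\item $\Z^n\subseteq\G$;
\item $\Nul=\{0\}$.
\end{enumerate}
If these conditions fail, then for some $\theta\in\Z^n$ there are infinitely many $\theta$-stable bricks with the same dimension vector.
\end{cor}

\begin{proof}
The results just quoted give (1)$\Rightarrow$(2)$\Rightarrow$(3), and they give the last sentence once the equivalence is known.

If $\Nul\neq\{0\}$, then $\Nul$ contains a nonzero integer vector by Theorem \ref{thm:main}(1). That vector is not in $\G$ by Lemma \ref{lem:q}. This proves (3)$\Rightarrow$(4).

If $A$ is $\tau$-tilting infinite, there are indecomposable $\tau$-rigid pairs $U^{(m)}$ with $\ell(U^{(m)})\to\infty$. Let $g_m$ be their $g$-vectors. A subsequence of $g_m/|g_m|$ converges to a nonzero vector, which lies in $\Nul$ by Proposition \ref{prop:limit}. This proves (4)$\Rightarrow$(1).
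\end{proof}

The function $q$ is explicit, so condition (4) reduces the $\tau$-tilting finiteness of a tame algebra to a question about finitely many quadratic forms.

\subsection{An example}

\begin{ex}
Take the quiver with vertex set $\Z/3$ and two arrows from $i$ to $i+1$ for each $i$, and let $A$ be its path algebra modulo the square of the arrow ideal. This is a string algebra, hence tame. It is shown in \cite{BST} to have no maximal green sequence. The module $P(i)$ has radical $S(i+1)^2$, and $I(i)$ modulo its socle is $S(i-1)^2$. Therefore
\[
h_{I(i)}(\theta)=\max(0,\theta_i,\theta_i+2\theta_{i-1}),\qquad
h^*_{P(i)}(\theta)=\max(0,-\theta_i,-\theta_i-2\theta_{i+1}).
\]
The positive and negative orthants lie in $\G$. Any other vector is, up to rotation, of the form $\theta=(x,-y,z)$ with $x,y\geq0$. Writing $z_\pm=\max(\pm z,0)$, we find
\[
q(\theta)=z^2+2xz_++2yz_-+
\begin{cases}
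2(x-y)^2&\text{if }x/2\leq y\leq2x,\\
(x-y)^2+\min(x,y)^2&\text{otherwise.}
\end{cases}
\]
So $\Nul$ consists of the three rays through $(1,-1,0)$, $(0,1,-1)$ and $(-1,0,1)$. The first ray lies in $\K_U$ both for $U=(P(3),0)$ and for $U=(0,P(3))$. By Theorem \ref{thm:main}(2), the half-plane $\{(x,-x,z):x>0\}$ lies outside $\G$. Its closure is the wall of the Kronecker bricks of dimension vector $(1,1,0)$.
\end{ex}

\section{$E$-invariants and the density of the chambers}\label{sec:E}

In this section $A$ is arbitrary. We show that the normalized $E$-invariant takes integer values and satisfies a monotonicity property. Together, these two facts force the Euclidean algorithm in a rational plane to reach a chamber.

\subsection{The normalized $E$-invariant}

Let $X=(X^{-1}\to X^0)$ be a two-term complex of projective modules. Its \emph{class} $x\in\Z^n$ is the class of $X^0$ minus that of $X^{-1}$, so that $x(N)=\hom(X^0,N)-\hom(X^{-1},N)$. For a module $N$ put
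\[
\sE(X,N)=\coker\bigl(\Hom(X^0,N)\to\Hom(X^{-1},N)\bigr).
\]
If $Y$ is another such complex, then $\sE(X,H^0Y)$ is the space of morphisms $X\to Y[1]$ in the homotopy category. Following \cite{DF}, for $\theta,\eta\in\Z^n$ let $E(\theta,\eta)$ be the minimum of $\dim\sE(X,H^0Y)$ over all $X$ of class $\theta$ and $Y$ of class $\eta$. The algebra is \emph{$E$-tame} if $E(\theta,\theta)=0$ for all $\theta\in\Z^n$.

For any fixed terms with the given classes, the minimum is attained on a dense open set of pairs of differentials. Indeed, the dimension is upper semicontinuous, and a general differential splits off the summands common to its source and target as a contractible complex. Taking direct sums of general complexes shows that $E$ is subadditive in each variable. Also $E(\theta,\eta)\leq|\theta||\eta|\dim A$.

For fixed $a_0,b_0\geq1$, division with remainder and subadditivity give
\[
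E(a\theta,b\eta)\leq\frac{ab}{a_0b_0}E(a_0\theta,b_0\eta)+O(a+b).
\]
So we may define
\[
e(\theta,\eta)=\lim_{a,b\to\infty}\frac{E(a\theta,b\eta)}{ab}=\inf_{a,b\geq1}\frac{E(a\theta,b\eta)}{ab}.
\]
This function is subadditive and positively homogeneous in each variable, and it is bounded by $|\theta||\eta|\dim A$. It is therefore locally Lipschitz on $\Q^n\times\Q^n$. It extends to a continuous function $e\colon\R^n\times\R^n\to\R_{\geq0}$, convex and positively homogeneous in each variable.

The proof of the next lemma adapts the division algebra argument in the regularity lemma of Ivanyos, Qiao and Subrahmanyam \cite{IQS}.

\begin{lem}\label{lem:integer}
Let $\theta,\eta\in\Z^n$. If $a\geq1$ is invertible in $k$, then $a^2$ divides $E(a\theta,a\eta)$. Consequently $e(\theta,\eta)$ is an integer, and it equals $E(a\theta,a\eta)/a^2$ for all sufficiently large such $a$.
\end{lem}

\begin{proof}
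Choose terms $P^{-1},P^0$ for the class $\theta$ and $Q^{-1},Q^0$ for the class $\eta$, and tensor them with $k^a$. The differentials are then $f=\sum_sf_s\otimes x_s$ and $g=\sum_tg_t\otimes y_t$. Here the $f_s$ and $g_t$ are bases of $\Hom(P^{-1},P^0)$ and $\Hom(Q^{-1},Q^0)$, and the $x_s,y_t$ are arbitrary elements of the matrix algebra $M_a(k)$. The number $E(a\theta,a\eta)$ is the least dimension of the cokernel of the map
\[
\Phi\colon\bigl(\Hom(P^0,Q^0)\oplus\Hom(P^{-1},Q^{-1})\bigr)\otimes M_a(k)\to\Hom(P^{-1},Q^0)\otimes M_a(k)
\]
sending $(u,v)$ to $uf-gv$. On the factor $M_a(k)$, the $x_s$ act by right multiplication and the $y_t$ by left multiplication. So $\Phi$ is a block matrix whose blocks are fixed $k$-linear combinations of the $a^2\times a^2$ matrices $y_t\otimes1$ and $1\otimes x_s^{\mathsf T}$. It suffices to show that its maximal rank is divisible by $a^2$. As $k$ is infinite, this rank does not change if we extend the field.

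Let $\omega\in k$ be a primitive $a$-th root of unity. Consider the quantum torus with invertible generators $u_1,v_1,u_2,v_2$, where $u_iv_i=\omega v_iu_i$ and generators with different indices commute. It is a domain, free of rank $a^4$ over the central subring $k[u_1^{\pm a},v_1^{\pm a},u_2^{\pm a},v_2^{\pm a}]$. Extending scalars to the fraction field $F$ of this subring gives a finite-dimensional domain, that is, a division algebra $\Delta$. We have $\Delta=\Delta_1\otimes_F\Delta_2$, where $\Delta_i$ is the central simple algebra of dimension $a^2$ generated by $u_i$ and $v_i$.

Identify each $\Delta_i\otimes_F\overline F$ with $M_a(\overline F)$. Since $F$ is infinite, $\Delta_i$ is Zariski dense in $M_a(\overline F)$. The maximal rank of $\Phi$ is therefore attained with all $y_t\in\Delta_1$ and all $x_s^{\mathsf T}\in\Delta_2$. For this choice $\Phi$ is a matrix over $\Delta$. Gaussian elimination over $\Delta$ makes it diagonal with entries $0$ and $1$, so its rank over $\overline F$ is a multiple of $a^2$.

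The last assertion holds because a convergent sequence of integers is eventually constant.
\end{proof}

\begin{lem}\label{lem:super}
For $\theta,\eta\in\R^n$ and $w,w'\in\R^n_{\geq0}$ we have
\[
e(\theta-w,\eta+w')-e(\theta-w,\eta)\geq e(\theta,\eta+w')-e(\theta,\eta).
\]
\end{lem}

\begin{proof}
By homogeneity and continuity, it is enough to prove the same inequality for $E$ and integer vectors. Let $W,W'$ be projective modules of classes $w,w'$. Take general complexes
\[
X'=(X^{-1}\oplus W\to X^0),\qquad Y'=(Y^{-1}\to Y^0\oplus W')
\]
of classes $\theta-w$ and $\eta+w'$. Let $X$ and $Y$ be obtained from them by deleting $W$ and $W'$. These complexes are also general, so the four pairs compute the four $E$-invariants in question. For every module $N$, the snake lemma gives an exact sequence, natural in $N$,
\[
\Hom(H^0X,N)\to\Hom(W,N)\to\sE(X',N)\to\sE(X,N)\to0.
\]
Let $C(N)$ be the cokernel of the first map, so that $\dim C(N)=\dim\sE(X',N)-\dim\sE(X,N)$. There is an epimorphism $H^0Y'\to H^0Y$. As $W$ is projective, it induces a surjection $C(H^0Y')\to C(H^0Y)$. Comparing dimensions gives
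\[
E(\theta-w,\eta+w')-E(\theta,\eta+w')\geq E(\theta-w,\eta)-E(\theta,\eta),
\]
which is the required inequality.
\end{proof}

\begin{lem}\label{lem:box}
Let $x,y\in\Z^n$ satisfy $e(x,y)=0$. If $cx<\theta<c'y$ for some $c,c'>0$, then $\theta$ lies in a chamber.
\end{lem}

\begin{proof}
The vectors $\theta$ satisfying these inequalities form an open set. It therefore suffices to show that none of them has a nonzero semistable module.

By Lemma \ref{lem:integer} there are complexes $X,Y$ of classes $ax,ay$ with $\sE(X,H^0Y)=0$. The functor $\sE(X,-)$ is right exact, so the modules on which it vanishes form a torsion class $\mathcal T$. This class contains $H^0Y$, and $x(L)\geq0$ for all $L\in\mathcal T$.

Let $N$ be $\theta$-semistable. A nonzero submodule $L\in\mathcal T$ would have $\theta(L)>cx(L)\geq0$, so there is none. Hence $\Hom(H^0Y,N)=0$, and thus $y(N)\leq0$. If $N$ were nonzero, we would get $\theta(N)<c'y(N)\leq0$, a contradiction.
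\end{proof}

\subsection{Chambers in rational planes}

\begin{prop}\label{prop:plane}
Let $\Pi\subseteq\R^n$ be a rational plane containing a vector $v>0$. Let $\theta\in\Pi$ be a vector that is not a real multiple of an integer vector. If $e(\eta,\eta)=0$ for all $\eta$ in a neighbourhood of $\theta$ in $\Pi$, then $\theta$ lies in a chamber.
\end{prop}

\begin{proof}
We may take $v\in\Z^n$. Let $\det$ be the alternating form on $\Pi$ that has the values $\pm1$ on bases of $\Pi\cap\Z^n$ and satisfies $\det(\theta,v)>0$. Put $H=\{z\in\Pi:\det(z,v)>0\}$. The identity $\det(y,v)\,x+\det(x,y)\,v=\det(x,v)\,y$ shows that
\begin{equation}\label{eq:order}
x,y\in H\text{ and }\det(x,y)>0\quad\Longrightarrow\quad x+tv=cy\ \text{ for some }t,c>0.
\end{equation}

The Euclidean algorithm produces bases $(x_m,y_m)$ of $\Pi\cap\Z^n$ with $\det(x_m,y_m)=1$, such that $\theta$ is in the interior of the cone $\Gamma_m=\R_{\geq0}x_m+\R_{\geq0}y_m$. The next basis is either $(x_m+y_m,y_m)$ or $(x_m,x_m+y_m)$. The ray through $\theta$ is irrational, so both kinds of step occur infinitely often and the cones $\Gamma_m$ shrink to this ray. After discarding finitely many terms, we may assume that $\Gamma_m\setminus\{0\}\subseteq H$ and that $e(z,z)=0$ for all $z\in\Gamma_m$.

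Subadditivity now gives
\[
e(x_m+y_m,y_m)\leq e(x_m,y_m),\qquad e(x_m,x_m+y_m)\leq e(x_m,y_m).
\]
The numbers $e(x_m,y_m)$ thus form a nonincreasing sequence, and they are nonnegative integers by Lemma \ref{lem:integer}. Discarding further terms, we may assume that they all equal some $\mu$.

Suppose that $\mu=0$. Applying \eqref{eq:order} to $(x_m,\theta)$ and to $(\theta,y_m)$ gives $cx_m<\theta<c'y_m$ with $c,c'>0$. Then $\theta$ lies in a chamber by Lemma \ref{lem:box}.

It remains to exclude $\mu>0$. Let $m$ be an index with $y_{m+1}=y_m$. The convex homogeneous function $e(-,y_m)$ takes the values $\mu$, $0$ and $\mu$ at $x_m$, $y_m$ and $x_m+y_m$. It is therefore linear on $\Gamma_m$, that is,
\begin{equation}\label{eq:linear}
e(z,y_m)=\mu\det(z,y_m)\qquad\text{for all }z\in\Gamma_m.
\end{equation}
Choose two such indices $m<m'$ with $y_{m'}\neq y_m$, and write $y=y_{m'}$. Then $\det(y,y_m)>0$, so $y+tv=cy_m$ for some $t,c>0$ by \eqref{eq:order}. Using \eqref{eq:linear} for both indices, we get
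\[
e(z,y+tv)-e(z,y)=\mu\det(z,y+tv)-\mu\det(z,y)=\mu t\det(z,v)
\]
for all $z\in\Gamma_{m'}$. Put $w=\varepsilon(v+\varepsilon\theta)$. For small $\varepsilon>0$ we have $w>0$ and $\theta-w\in\Gamma_{m'}$. Lemma \ref{lem:super}, with $\eta=y$ and $w'=tv$, then gives
\[
\mu t\det(\theta-w,v)\geq\mu t\det(\theta,v).
\]
This is impossible, since $\det(w,v)=\varepsilon^2\det(\theta,v)>0$.
\end{proof}

\begin{theorem}\label{thm:dense}
Let $A$ be any algebra, and let $\Omega$ be the interior of $\{\theta\in\R^n:e(\theta,\theta)=0\}$. Then the union of the chambers has closure $\overline\Omega$. Moreover, the following are equivalent:
\begin{enumerate}
\item $A$ is $g$-tame, that is, $\G$ is dense in $\R^n$;
\item for every $\theta\in\Z^n$ there is an integer $a\geq1$ with $E(a\theta,a\theta)=0$;
\item for every rational plane $\Pi$ containing a vector $v>0$, the set $\W\cap\Pi$ is a union of rational rays.
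\end{enumerate}
\end{theorem}

\begin{proof}
An integer vector in a cone $\C_U$ is a nonnegative integer combination of the $g_i$. So it is the class of a two-term complex $X$ with no nonzero morphism $X\to X[1]$, by \cite[Section 3]{AIR}. Hence $e(\theta,\theta)=0$ for all $\theta\in\G$, and every chamber is contained in $\Omega$. If $n=1$, then $\G=\R$ and there is nothing more to prove. Assume that $n\geq2$.

Call a vector \emph{admissible} if it lies in a rational plane containing $(1,\dots,1)$ and is not a real multiple of an integer vector. Every rational vector lies in such a plane, so the admissible vectors are dense in $\R^n$. By Proposition \ref{prop:plane}, those in $\Omega$ lie in chambers. This proves the first assertion.

Consequently (1) holds if and only if $\Omega$ is dense. By continuity and homogeneity, this means that $e(\theta,\theta)=0$ for all $\theta\in\Z^n$. By Lemma \ref{lem:integer} and the formula for $e$ as an infimum, that is equivalent to (2). In this case $\Omega=\R^n$, and Proposition \ref{prop:plane} gives (3). Finally, (3) implies that all admissible vectors lie in chambers, which gives (1).
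\end{proof}

\begin{cor}
Every $E$-tame algebra is $g$-tame. An algebra with two simple modules is $\tau$-tilting tame if and only if it is $g$-tame.
\end{cor}

\begin{proof}
An $E$-tame algebra satisfies condition (2) with $a=1$. If $n=2$ and $A$ is $g$-tame, then condition (3) for $\Pi=\R^2$ shows that $\W$ has measure zero. Conversely, a set of measure zero has dense complement.
\end{proof}

\begin{rmk}
By Theorem \ref{thm:dense}, the conjecture of Plamondon and Yurikusa is equivalent to the statement that the algebraic condition (2) characterizes $\tau$-tilting tame algebras. The condition is necessary for every algebra. It is sufficient for $n\leq2$, and for tame algebras both properties always hold. In general, condition (3) controls $\W$ only on a countable family of planes. For $n\geq3$ this does not determine the measure of $\W$, and the sufficiency remains open.
\end{rmk}

\end{document}
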